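# Lorentz Invariance of Scattering from Locality and Positivity of the Energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider massive quantum field theories in four dimensions which are local, translation covariant and satisfy the spectrum condition. We assume no Lorentz symmetry, no rotation symmetry and no geometric action of modular objects. It is shown that the two-particle S-matrix of such a theory is nevertheless Poincaré invariant. If the particles cannot be divided into two groups which do not scatter off each other, the whole S-matrix is Poincaré and PCT invariant. If the theory is also asymptotically complete, the modular objects of the wedge algebras generate a representation of the proper Poincaré group which acts covariantly on these algebras. Geometric modular action, the Bisognano–Wichmann property and wedge duality are thus consequences of interaction.

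**Table of Contents**

- I. Introduction
- II. Nets, Wedges and Particles
- III. Modular Action and Collision Theory
  - 3.1. The Modular Groups Commute With the S-Matrix
  - 3.2. Transition Amplitudes and Cross Sections
- IV. The Symmetry Group of the S-Matrix
  - 4.1. Symmetries at Sharp Momentum
  - 4.2. Collisions Fix the Momentum Dependence
  - 4.3. Poincaré Invariance of the S-Matrix
- V. From the S-Matrix Back to the Net
  - 5.1. Analytic Continuation to the Complex Lorentz Group
  - 5.2. The Modular Objects on the One-Particle Space
  - 5.3. Covariance, Duality and Geometric Modular Action
- VI. Summary and Further Remarks
- Appendix. Entire Functions on the Lorentz Group

## I. Introduction

In [3], Borchers proved that the modular objects of a wedge algebra in a vacuum representation act on the translations as the boosts and the reflection belonging to the wedge. In two dimensions this produces Poincaré covariance out of locality and the spectrum condition. In higher dimensions it does not: Yngvason [21] found generalized free fields whose modular groups act nonlocally along the edge of the wedge; see also [13].

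Buchholz, Dreyer, Florig and Summers [8] therefore took geometric action as a postulate. The core of their Condition of Geometric Modular Action is that each modular conjugation $J_W$ permutes the wedge algebras. From this and some supplementary conditions they derived the Poincaré group and a covariant representation of it. There remains the question of why a physical theory should obey such a condition. Put more directly: can a local theory of positive energy exhibit a violation of Lorentz symmetry in a scattering experiment?

Two kinds of results bear on this question. Without Lorentz covariance, it is known that the energy-momentum spectrum and the dispersion laws of particles are Lorentz invariant [4][5]; a recent modular treatment is in [18]. For tempered fields there is also the finite covariance theorem of Bros, Epstein and Glaser [6], conjectured by Streater. With Lorentz covariance *assumed*, the geometric action of the modular objects was established for Wightman fields by Bisognano and Wichmann [2], and for asymptotically complete theories by Mund [20] and by Dybalski and Morinelli [12]; see also Davidson [11]. To our knowledge, neither the Lorentz invariance of the S-matrix nor that of the net has been derived from locality and the spectrum condition.

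We do so here for massive theories. The counterexamples of [21] are free, and the following condition, made precise in Section 3.2, is enough to exclude them.

**Interaction Condition.** *The particles of the theory cannot be divided into two groups which do not scatter off each other.*

**Main Theorem.** *Consider a local, translation covariant net on $\mathbb R^4$ which has positive energy, a mass gap and finitely many types of particles, in the sense of the Standing Assumptions of Chapter II.*

1. *All unpolarized cross sections for collisions of two particles are Lorentz invariant. The translations on the one-particle space extend to a unitary representation of $ISL(2,\mathbb C)$ which leaves the two-particle S-matrix invariant.*
2. *If the Interaction Condition holds, the modular objects of the wedge algebras generate a representation of the proper Poincaré group $\mathcal P_+$ on the one-particle space. The whole S-matrix is Poincaré and PCT invariant.*
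3. *If the theory is moreover asymptotically complete, the translations extend to an (anti)unitary representation $U$ of $\mathcal P_+$ on the full Hilbert space such that, for all wedges $W$ and all $\lambda\in\mathcal P_+$,*
$$\Delta_W^{it}=U(\Lambda_W(t)),\quad J_W=U(j_W),\quad U(\lambda)\mathcal R(W)U(\lambda)^{-1}=\mathcal R(\lambda W),\quad \mathcal R(W)'=\mathcal R(W').$$
*If the net satisfies Haag duality, it is itself Poincaré covariant.*

Here $\Lambda_W(t)$ and $j_W$ are the boosts and the reflection belonging to $W$.

Chapter II fixes the framework and shows that even the quadratic shape of the light cone need not be put in by hand. In Chapter III we prove that the modular groups commute with the S-matrix, whether or not they act locally. Nonlocality along the edge is harmless, because almost all configurations of particles separate in the direction normal to the edge. The idea of transporting modular objects through Haag–Ruelle theory is taken from [11][20], where it is used for covariant nets, and goes back to Landau [17].

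One thus obtains symmetries of the S-matrix covering every Lorentz transformation. However, they obey the group law only up to unitary matrices depending measurably on the momentum. Chapter IV determines these matrices. The result is in the spirit of Coleman and Mandula [10] and of Garber and Reeh [14]. Their theorems presuppose Poincaré invariance and regularity of the generators, so a different proof is needed. In Chapter V the resulting representation is identified with the modular data and carried back to the algebras. Chapter VI states the limits of the result.

## II. Nets, Wedges and Particles

Let $\mathcal O\mapsto\mathcal A(\mathcal O)$ be an isotonous net of von Neumann algebras on a separable Hilbert space $\mathcal H$, indexed by the open double cones in $\mathbb R^4$. The elements of these algebras are called local. We write $H_m=\{p\mid p^2=m^2,\ p^0>0\}$.

**Standing Assumptions.**

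(i) *Algebras of spacelike separated double cones commute.*

(ii) *There is a strongly continuous unitary representation $U(x)=e^{iP\cdot x}$ of $\mathbb R^4$ with $U(x)\mathcal A(\mathcal O)U(-x)=\mathcal A(\mathcal O+x)$. Its invariant vectors are the multiples of a unit vector $\Omega$, which is cyclic for every $\mathcal A(\mathcal O)$.*

(iii) *The spectral measure $E$ of $P$ is supported in $\{0\}\cup\bigcup_{m\ge\mu}H_m$ for some $\mu>0$.*

(iv) *A finite nonempty set of particle masses is given. For each such mass $m$, the restriction of $U$ to $E(H_m)\mathcal H$ has finite nonzero multiplicity, and $E(H_m)\mathcal L_m\Omega$ is dense in $E(H_m)\mathcal H$. Here $\mathcal L_m$ consists of the local operators $A$ for which $A\Omega$ has no mass spectrum in some punctured neighborhood of $m$.*

The density requirement in (iv) is automatic if $H_m$ is isolated in the spectrum. Let $\mathsf H$ be the union of the given shells, and let $\mathcal H_1=E(\mathsf H)\mathcal H$ be the one-particle space.

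Wedges are the Poincaré transforms of $W_R=\{x\mid x^1>|x^0|\}$, and $\mathcal W_0$ denotes the set of wedges whose edge contains the origin. The algebra $\mathcal R(W)$ is generated by the $\mathcal A(\mathcal O)$ with $\mathcal O\subset W$. Its modular objects with respect to $\Omega$ are $\Delta_W$ and $J_W$.

We recall Borchers' theorem [3]. Let $\Omega$ be cyclic and separating for $\mathcal R$, and let $V(s)$ be a unitary group with positive generator which fixes $\Omega$. If $V(s)\mathcal RV(-s)\subset\mathcal R$ for $\pm s\geq0$, then $\Delta^{it}V(s)\Delta^{-it}=V(e^{\mp2\pi t}s)$ and $JV(s)J=V(-s)$. Translations along the edge of $W$ commute with the modular objects of $\mathcal R(W)$. Hence, for $W\in\mathcal W_0$,
$$\Delta_W^{it}U(x)\Delta_W^{-it}=U(\Lambda_W(t)x),\qquad J_WU(x)J_W=U(j_Wx).\tag{2.1}$$
Here $\Lambda_W(t)$ is the boost of rapidity $-2\pi t$ preserving $W$, and $j_W$ is the reflection about the edge.

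By (2.1), the modular objects leave $\mathcal H_1$ invariant. We denote their restrictions by the same symbols. Since the boosts generate the Lorentz group, the measure class and the multiplicity function of $U$ on each shell are Lorentz invariant. Therefore
$$\mathcal H_1=\int^\oplus_{\mathsf H}\mathfrak h_p\,dp,\qquad dp=d^3p/p^0,\tag{2.2}$$
where $\dim\mathfrak h_p$ is finite and constant on each shell. The same holds for every subspace of $\mathcal H_1$ which is invariant under the translations and the modular groups.

One might suspect that Lorentz symmetry has entered through the shape of the light cone in (i) and (iii). The next proposition, which is not needed later, shows that one only has to use the *same* cone in both places.

**Proposition 2.1.** *Let $C\subset\mathbb R^4$ be a closed convex cone with interior points and with $C\cap-C=\{0\}$. Let a net on the bounded open sets satisfy (ii), and let $\mathcal A(\mathcal O_1)$ and $\mathcal A(\mathcal O_2)$ commute whenever $\mathcal O_1-\mathcal O_2$ does not meet $C\cup-C$. If the spectrum lies in the dual cone of $C$ and spans the dual space, then $C$ is the forward cone of a Lorentzian quadratic form.*

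*Proof.* Take $\ell_1,\ell_2\in\partial C$ with $\ell_1+\ell_2$ in the interior of $C$. Either of the two may be prescribed in $\partial C\setminus\{0\}$. Take linear functionals $\kappa_1,\kappa_2$, nonnegative on $C$, with $\kappa_i(\ell_j)=\delta_{ij}$.

The algebras of $W=\{\kappa_1>0>\kappa_2\}$ and of $-W$ commute, so Borchers' theorem applies. The modular group of $W$ acts on the translations by linear maps $\Lambda(t)$ which multiply $\ell_1$ by $e^{-2\pi t}$, multiply $\ell_2$ by $e^{2\pi t}$, and fix $N=\ker\kappa_1\cap\ker\kappa_2$.

The cone $\widehat C\supset C$ of translations with positive generator is closed, contains no line, and is invariant under $\Lambda(t)$. For $x\in\widehat C$ one has $\kappa_1(x)\ell_1=\lim_{t\to-\infty}e^{2\pi t}\Lambda(t)x\in\widehat C$, so $\kappa_1(x)\geq0$. Up to a factor, every functional supporting $C$ at a nonzero boundary point occurs as $\kappa_1$. Thus $\widehat C=C$.

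The invariance of $C$ under $\Lambda(t)$ now gives
$$C=\{\alpha\ell_1+\beta\ell_2+x\mid \alpha,\beta\geq0,\ x\in N,\ \alpha\beta\geq n(x)^2\},$$
where $n$ is the gauge of the convex body $\{x\in N\mid\ell_1+\ell_2+x\in C\}$. By Alexandrov's theorem on convex functions, $\ell_1$ can be chosen so that $\partial C$ has a second order Taylor expansion there. Then the function $n^2$, which is homogeneous of degree two, has such an expansion at $0$. It is therefore a quadratic form, and it is positive definite. ∎

## III. Modular Action and Collision Theory

We first recall the facts of Haag–Ruelle theory [1][15]. Their proofs do not use Lorentz covariance. Put
$$A(f)=\int f(x)U(x)AU(-x)\,d^4x,\qquad \tilde f(p)=\int f(x)e^{ip\cdot x}d^4x.$$
Let $A\in\mathcal L_m$, and let $\tilde f\in C_c^\infty(\mathbb R^4)$ be supported so close to $H_m$ that $\xi=A(f)\Omega\in E(H_m)\mathcal H$. Set
$$\tilde f_\tau(p)=e^{i\tau(p^0-\omega)}\tilde f(p),\qquad\omega=(\vec p^{\,2}+m^2)^{1/2}.$$
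We call $A(f_\tau)$ a creation operator for $\xi$.

The velocity support of $f$ is $\{(1,\vec p/\omega)\mid p\in\operatorname{supp}\tilde f\}$. The norm $\|f_\tau\|_1$ is polynomially bounded in $\tau$. For any neighborhood $\mathcal V$ of the velocity support, the integral of $|f_\tau|$ outside $\tau\mathcal V$ decreases rapidly.

For disjoint velocity supports, $A_1(f_{1,\tau})\cdots A_n(f_{n,\tau})\Omega$ converges as $\tau\to\pm\infty$ to vectors $(\xi_1\times\cdots\times\xi_n)_{\rm out/in}$. These define isometries $M_{\rm out},M_{\rm in}$ from the symmetric Fock space $\Gamma(\mathcal H_1)$ into $\mathcal H$. The isometries intertwine the translations and do not depend on the Lorentz frame used in the construction. The S-matrix is $S=M_{\rm out}^*M_{\rm in}$.

### 3.1. The Modular Groups Commute With the S-Matrix

**Theorem 3.1.1.** *For every wedge $W$ one has*
$$\Delta_W^{it}M_{\rm out}=M_{\rm out}\Gamma(\Delta_W^{it}),\qquad J_WM_{\rm out}=M_{\rm in}\Gamma(J_W),$$
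*and the same relations with "out" and "in" exchanged. Consequently $\Gamma(\Delta_W^{it})$ commutes with $S$, and $\Gamma(J_W)S\,\Gamma(J_W)=S^*$.*

*Proof.* After a translation and a choice of frame we may take $W=W_R$, and we drop the index. Let
$$\mathcal B=\bigcup_{a\in W}\mathcal R(W-a)\cap\mathcal R(W+a)'.$$
This set contains the local operators. By (2.1) it is stable under the adjoint actions of $\Delta^{it}$ and $J$. For $A,B\in\mathcal B$ there is a $c\in W$ such that their translates by $x$ and $y$ commute whenever $\pm(x-y)\in W+c$.

Call $(p_1,\dots,p_n)\in\mathsf H^n$ *regular* if the numbers $p_k^1/p_k^0$ are distinct. The regular tuples form an open set of full measure which is invariant under $\Lambda(t)$. Fix one. The differences of the vectors $p_k/p_k^0$ then lie in $W\cup W'$.

Choose small disjoint neighborhoods $\mathcal U_k$ of the $p_k$ and a small $\varepsilon>0$. Let $A_k(f_{k,\tau})$ and $B_k(\tau)$ be creation operators for vectors $\xi_k$ and $\eta_k$, with momentum supports in $\mathcal U_k$. For $|t|\le\varepsilon$ put
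$$C_k(\tau)=\Delta^{it}A_k(f_{k,\tau})\Delta^{-it}=(\Delta^{it}A_k\Delta^{-it})\big(f_{k,\tau}\circ\Lambda(t)^{-1}\big).$$
This is a smeared element of $\mathcal B$. If the $\mathcal U_k$ and $\varepsilon$ are small enough, depending only on the tuple, the following two statements hold.

- For $k\neq l$, the commutators of $B_k(\tau)^*$ and $C_k(\tau)$ with $B_l(\tau)^*$ and $C_l(\tau)$ decrease rapidly in $\tau$. Indeed, the differences of the velocity supports, boosted or not, lie in compact subsets of $W\cup W'$.
- $B_k(\tau)^*C_k(\tau)\Omega=\langle\eta_k,\Delta^{it}\xi_k\rangle\Omega$. Indeed, this vector has spectral support in $\Lambda(t)\mathcal U_k-\mathcal U_k$, which meets the spectrum at most in $0$.

Reordering the operators into pairs, we obtain
$$\big\langle(\eta_1\times\cdots\times\eta_n)_{\rm out},\Delta^{it}(\xi_1\times\cdots\times\xi_n)_{\rm out}\big\rangle=\lim_{\tau\to\infty}\Big\langle\Omega,\prod_kB_k(\tau)^*C_k(\tau)\,\Omega\Big\rangle=\prod_k\langle\eta_k,\Delta^{it}\xi_k\rangle.$$
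By (iv) and continuity, this holds for all one-particle vectors $\xi_k,\eta_k$ supported in $\mathcal U_k$. If the $\xi_k$ are supported in smaller neighborhoods and $\varepsilon$ is decreased, we may take $\eta_k=\Delta^{it}\xi_k$. Equality then holds in the Cauchy–Schwarz inequality, and so
$$\Delta^{it}(\xi_1\times\cdots\times\xi_n)_{\rm out}=(\Delta^{it}\xi_1\times\cdots\times\Delta^{it}\xi_n)_{\rm out}.$$

By linearity, a single $\varepsilon$ serves for all wave functions supported in a given compact set of regular tuples. Applying this to the set swept out by a compact support under a bounded interval of boosts, and iterating, gives the relation for all $t$. Such wave functions are dense. The incoming case is identical.

For $J$, take $C_k(\tau)=JA_k(f_{k,\tau})J$. This is the element $JA_kJ\in\mathcal B$ smeared with $\overline{f_{k,\tau}\circ j}$. It transfers momenta near $-jp_k\in\mathsf H$, and the smearing function is concentrated near $(-\tau)(-jp_k/p_k^0)$. Compare it with creation operators $B_k(-\tau)$ supported near $-jp_k$. The same computation yields $J(\xi_1\times\cdots\times\xi_n)_{\rm out}=(J\xi_1\times\cdots\times J\xi_n)_{\rm in}$. ∎

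### 3.2. Transition Amplitudes and Cross Sections

Define the bounded operator $T:\mathcal H_1\otimes\mathcal H_1\to\mathcal H$ by
$$T(\xi\otimes\eta)=(\xi\times\eta)_{\rm out}-(\xi\times\eta)_{\rm in}.$$
It is symmetric in $\xi$ and $\eta$. It intertwines the translations and, by Theorem 3.1.1, the modular groups.

Disintegrate $dp\,dq=d\sigma_k\,d^4k$ with respect to $k=p+q$. For almost every $k$, the measure $\sigma_k$ is carried by a finite union $\Sigma_k$ of two-spheres. Let $\int^\oplus\mathcal H(k)\,d^4k$ be the absolutely continuous subspace of $P$. Then $T=\int^\oplus T_k\,d^4k$.

**Lemma 3.2.1.** *There is a measurable family of linear maps $T(p,q):\mathfrak h_p\otimes\mathfrak h_q\to\mathcal H(p+q)$ such that, for almost every $k$,*
$$T_k\Phi=\int_{\Sigma_k}T(p,q)\Phi(p,q)\,d\sigma_k.\tag{3.2.1}$$
*The Hilbert–Schmidt norm of $T(p,q)$ is Lorentz invariant almost everywhere. In particular, $T_k$ is a Hilbert–Schmidt operator.*

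*Proof.* Let $A(f_\tau)$ and $B(g_\tau)$ create $\xi$ and $\eta$, and put $\dot A=\partial_\tau A(f_\tau)|_{\tau=0}$. Then $\dot A\Omega=0$. By locality, the vector
$$c(\vec y)=[\dot A,\,U(\vec y)B(g)U(-\vec y)]\,\Omega$$
decreases rapidly in $\vec y\in\mathbb R^3$.

Let $h_1,h_2\in C_c^\infty(\mathbb R^3)$ have disjoint velocity supports. Put $\check h_i(x)=(2\pi)^{-3}\int h_i(\vec p)e^{-ip\cdot x}d^3p$, with $p$ on the respective shell. Use $h_1\tilde f$ and $h_2\tilde g$ to construct the scattering states of $h_1\xi$ and $h_2\eta$. Integration of the $\tau$-derivative of the approximating vector gives
$$T(h_1\xi\otimes h_2\eta)=\int d^3y\int d^4x\,F_{\vec y}(x)\,U(x)c(\vec y),\qquad F_{\vec y}(x)=\check h_1(x)\check h_2(x+\vec y).$$
The map $(p,q)\mapsto p+q$ is a submersion where $p$ and $q$ are not parallel. Hence
$$\tilde F_{\vec y}(k)=(2\pi)^{-2}\int h_1(\vec p)h_2(\vec q)\,e^{i\vec q\cdot\vec y}\,p^0q^0\,d\sigma_k$$
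is smooth with fixed compact support, and its derivatives are polynomially bounded in $\vec y$. Thus the integrals converge absolutely, and for almost every $k$
$$T_k(h_1\xi\otimes h_2\eta)=\int h_1h_2\;t\,d\sigma_k,\qquad t(p,q)=\frac{p^0q^0}{(2\pi)^2}\int e^{i\vec q\cdot\vec y}\,c(\vec y)(k)\,d^3y.$$
By Minkowski's inequality, $\int\|c(\vec y)(k)\|d^3y$ is square integrable in $k$. So $t$ is bounded on almost every sphere. Countably many products $h_1h_2$ span a dense space of continuous functions on each sphere. The formula therefore extends from $h_1h_2$ to all bounded measurable functions on the sphere.

Choose a countable total set of such vectors $\xi$. Up to a null set, $\mathsf H$ is a countable disjoint union of sets, on each of which finitely many of the $\xi(p)$ form a basis of $\mathfrak h_p$ with uniformly bounded dual basis. This yields a kernel $T(p,q)$ for which (3.2.1) holds whenever $\Phi$ is supported in finitely many products of these sets.

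Such a kernel is determined almost everywhere by $T$. Now $\Delta_W^{it}$ maps the fibers over $p$, $q$ and $k$ unitarily onto the fibers over the boosted momenta, and $T$ intertwines these actions. Hence $\|T(p,q)\|_{HS}$ is Lorentz invariant. On each pair of shells it is thus a function of $p\cdot q$, and so it is constant on almost every sphere. Therefore (3.2.1) holds for all $\Phi$. ∎

Up to normalization, the amplitude of a reaction $2\to n$ is the kernel of the $n$-particle component of $M_{\rm out}^*T$. This kernel exists because $T_k$ is Hilbert–Schmidt. The operator intertwines the modular groups, so the argument just used gives:

**Corollary 3.2.2.** *For every reaction $2\to n$, the squared modulus of the amplitude, summed over the internal states of all particles, is almost everywhere a Lorentz invariant function of the momenta.*

We can now state our condition precisely.

**Interaction Condition.** *There is no orthogonal decomposition $\mathcal H_1=\mathcal H_a\oplus\mathcal H_b$ into nonzero translation invariant subspaces with $T(\mathcal H_a\otimes\mathcal H_b)=0$.*

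For one shell of multiplicity one, this just says that $T\neq0$. Indeed, if $T\neq0$, then $T(p,q)\ne0$ for a set of values of $p\cdot q$ of positive measure. Given a decomposition as above, the indicator function of the spectral support of $\mathcal H_a$ would be reproduced by convolution with a bounded radial probability density of compact support. It would then be continuous, and hence constant.

## IV. The Symmetry Group of the S-Matrix

Call $\xi\in\mathcal H_1$ *inert* if $T(\xi\otimes\eta)=0$ for all $\eta\in\mathcal H_1$. Let $\mathcal K$ be the orthogonal complement of the inert vectors. It is invariant under the translations and the modular groups, so it has the form (2.2). The Interaction Condition implies $\mathcal K=\mathcal H_1$, since otherwise one could take for $\mathcal H_a$ a proper spectral subspace of the inert vectors.

We may assume $\mathcal K\ne0$. In this chapter $\mathfrak h_p$ denotes the fiber of $\mathcal K$, and shells on which it vanishes are discarded. Let $S_{\mathcal K}$ be the compression of $S$ to $\Gamma(\mathcal K)$. Let $K=T^*T$ on $\mathcal K\otimes\mathcal K$, with kernel $K(p,q;p',q')=T(p,q)^*T(p',q')$.

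Write $L=SL(2,\mathbb C)$, and let $\Lambda_W(t)$ also denote the lift of the boosts to $L$. Let $\mathcal G$ be the group of pairs $(g,\Lambda)$, with $g$ unitary on $\mathcal K$ and $\Lambda\in L$, such that
$$gU(x)g^{-1}=U(\Lambda x),\qquad[g\otimes g,K]=0,\qquad[\Gamma(g),S_{\mathcal K}]=0.$$
We give it the strong topology. The kernel $\mathcal N$ of $\mathcal G\to L$ is a closed subgroup of the unitary group of $\mathcal K$. Its elements $u$ are measurable families of unitaries $u(p)$ on $\mathfrak h_p$.

By Theorem 3.1.1, $\mathcal G$ contains the pairs $(\Delta_W^{it},\Lambda_W(t))$ for $W\in\mathcal W_0$. The boost generators span the Lie algebra of $L$. Products of six modular groups therefore give a continuous local section of $\mathcal G\to L$, and $\mathcal G$ is a principal $\mathcal N$-bundle over $L$.

Let $\mathcal G_0$ and $\mathcal N_0$ be the arc components of the identity in $\mathcal G$ and $\mathcal N$. Since $L$ is simply connected, the homotopy sequence gives $\mathcal G_0\cap\mathcal N=\mathcal N_0$. So we have an exact sequence with continuous local sections,
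$$1\to\mathcal N_0\to\mathcal G_0\to L\to1.\tag{4.1}$$
We shall prove that $\mathcal N_0$ is a Lie group, which implies that (4.1) splits.

### 4.1. Symmetries at Sharp Momentum

A *collision* is a quadruple $(p,q;p',q')$ with $p+q=p'+q'$, where $p'$ lies on the shell of $p$ and $q'$ on the shell of $q$. The collisions carry the measure $dp\,d\nu_p$, where $d\nu_p=dq\,d\sigma_{p+q}(p',q')$. For $u\in\mathcal N$ and almost every collision,
$$(u(p)\otimes u(q))\,K(p,q;p',q')=K(p,q;p',q')\,(u(p')\otimes u(q')).\tag{4.1.1}$$
Strong convergence in $\mathcal N$ is merely local convergence in measure. We first show that (4.1.1) improves this to pointwise convergence.

**Lemma 4.1.1.** *For almost every $p$ there is a continuous unitary representation $\pi_p$ of $\mathcal N_0$ on $\mathfrak h_p$, such that each $u\in\mathcal N_0$ satisfies $u(p)=\pi_p(u)$ almost everywhere.*

*Proof.* Let $e(p)$ be the largest projection on $\mathfrak h_p$ with $(e(p)\otimes1)K(p,\cdot)=0$ $\nu_p$-almost everywhere. It is measurable in $p$, being the projection onto the kernel of the matrix
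$$\int\operatorname{tr}_2(KK^*)\,(1+\|K\|^2)^{-1}e^{-q^0}\,d\nu_p.$$
For every pair of shells, the compression of $K=T^*T$ by $eE(H_m)\otimes E(H_{m'})$ vanishes. Hence the range of $e$ is inert, and $e=0$.

Let $\mathcal D$ be a countable dense subgroup of $\mathcal N_0$, and fix Borel representatives of its elements. Almost every $p$ has the following three properties:

- $e(p)=0$;
- $u\mapsto u(p)$ is a homomorphism on $\mathcal D$;
- (4.1.1) holds $\nu_p$-almost everywhere for all $u\in\mathcal D$.

Fix such a $p$. The three maps sending a collision with this $p$ to $q$, to $p'$ and to $q'$ are submersions wherever the four momenta are pairwise nonparallel. This is because the tangent spaces of the shells at two nonparallel momenta span $\mathbb R^4$. Preimages of null sets under these maps are thus $\nu_p$-null.

Let $u_n\to1$ in $\mathcal D$, and let $w$ be a limit point of the sequence $u_n(p)$. Pass to a subsequence with $u_n(p)\to w$ and $u_n\to1$ almost everywhere. In the limit, (4.1.1) becomes $((w-1)\otimes1)K(p,\cdot)=0$ $\nu_p$-almost everywhere. So $w=1$.

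Thus $u\mapsto u(p)$ is continuous on $\mathcal D$, and it extends to a continuous homomorphism $\pi_p$ on $\mathcal N_0$. The last assertion follows by approximating $u$ almost everywhere by a sequence in $\mathcal D$. ∎

The group $\mathcal G_0$ acts on the finite-dimensional continuous unitary representations of $\mathcal N_0$ by $(g\cdot\sigma)(u)=\sigma(g^{-1}ug)$. On equivalence classes this is an action of $L$, and the characters of $\Lambda\cdot\sigma$ depend continuously on $\Lambda$. In particular, a connected subgroup of $L$ which permutes finitely many classes fixes each of them.

**Lemma 4.1.2.** *There is a finite decomposition $\mathcal K=\bigoplus_i\mathcal K_i$, with $\mathcal K_i\cong L^2(H_{m_i},\mathbb C^{d_i})$, in which $U(x)$ acts by $e^{ip\cdot x}$ and $u\in\mathcal N_0$ acts by matrices $\sigma_p^i(u)$. These matrices are jointly continuous in $(p,u)$. For all $p\in H_{m_i}$ and $\Lambda\in L$, the representation $\sigma^i_p$ is irreducible and $\sigma^i_{\Lambda p}\simeq\Lambda\cdot\sigma_p^i$.*

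*Proof.* An element $g\in\mathcal G_0$ over $\Lambda$ maps $\mathfrak h_p$ unitarily onto $\mathfrak h_{\Lambda p}$. So for each $\Lambda$ one has $\pi_{\Lambda p}\simeq\Lambda\cdot\pi_p$ for almost all $p$. This is a measurable condition on $(\Lambda,p)$, since it amounts to the equality of the characters on $\mathcal D$. By Fubini's theorem, each shell contains a point $p_*$ with $\pi_{\Lambda p_*}\simeq\Lambda\cdot\pi_{p_*}$ for almost all $\Lambda$.

If $Rp_*=p_*$, then $\Lambda R\cdot\pi_{p_*}\simeq\Lambda\cdot\pi_{p_*}$ for almost all $\Lambda$, so $R$ fixes the class of $\pi_{p_*}$. The stabilizer of $p_*$ is connected. It therefore fixes the class of each irreducible constituent $\sigma^i$ of $\pi_{p_*}$. We list these constituents with multiplicity.

The bundle $\mathcal G_0\to L$ is trivial over the contractible set of pure boosts from the rest frame of $p_*$. Hence there is a continuous family $g_p\in\mathcal G_0$ whose Lorentz parts take $p_*$ to $p$. Put $\sigma_p^i=g_p\cdot\sigma^i$. These representations have the stated continuity and covariance, and $\pi_p\simeq\bigoplus_i\sigma_p^i$ almost everywhere on the shell. A measurable choice of intertwining unitaries completes the proof. ∎

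### 4.2. Collisions Fix the Momentum Dependence

We need a form of the classical theorem on collision invariants which uses only a set of collisions of positive measure.

**Lemma 4.2.1.** *Let $\vartheta_1,\vartheta_2$ be continuous real functions on $H_{m_1},H_{m_2}$. Suppose that*
$$\vartheta_1(p)+\vartheta_2(q)=\vartheta_1(p')+\vartheta_2(q')\tag{4.2.1}$$
*on a Lorentz invariant set $\mathsf C$ of collisions which contains a set of positive measure. Then $\vartheta_1(p)=a\cdot p+c_1$ and $\vartheta_2(q)=a\cdot q+c_2$, with the same $a\in\mathbb R^4$.*

*Proof.* We may take $\mathsf C$ closed. Convolution over $L$ preserves (4.2.1), and the asserted solutions form a finite-dimensional space. So we may also assume that $\vartheta_1$ and $\vartheta_2$ are smooth.

Choose a density point of $\mathsf C$ at which $p\neq p'$ and $p$ is not parallel to $q$. Let $(p,q;p',q')$ be any point of its Lorentz orbit. It is again a density point, so the difference of the two sides of (4.2.1) vanishes there with all its derivatives.

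Choose a smooth local section of the map $(p',q')\mapsto p'+q'$ through the given point. Along it, the right side of (4.2.1) becomes a smooth function $\psi(k)$. The function $\vartheta_1(\tilde p)+\vartheta_2(\tilde q)-\psi(\tilde p+\tilde q)$ then vanishes to infinite order at $(p,q)$.

Subtract the linear function $d\psi_{p+q}$ from each of $\vartheta_1$, $\vartheta_2$ and $\psi$. The three new functions are critical at $p$, $q$ and $p+q$, respectively. Their Hessians satisfy
$$h_1(v)+h_2(w)=h(v+w)\qquad\text{for }v\perp p,\ w\perp q.$$
If $v$ is orthogonal to both $p$ and $q$, this gives $h_1(v)=h(v)=h_2(v)$ and $h_1(v)+h_2(-v)=0$. Hence $h_1(v)=0$.

The covariant Hessian of a linear function on $H_{m_1}$ is a multiple of the Riemannian metric $\gamma$. So the covariant Hessian of $\vartheta_1$ is a multiple of $\gamma$ on the plane $\{p,q\}^\perp$. Along the orbit, every $p$ and every tangent two-plane at $p$ occurs. Hence $\nabla^2\vartheta_1=\lambda\gamma$ for some function $\lambda$.

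The contracted Ricci identity gives $d\lambda=3\,d\lambda-2m_1^{-2}d\vartheta_1$. Thus $\nabla^2\vartheta_1=m_1^{-2}(\vartheta_1-c_1)\gamma$ for a constant $c_1$. By integration along geodesics, $\vartheta_1-c_1$ is determined by its value and its differential at one point. The linear functions solve the same equation and realize all such data. So $\vartheta_1=a_1\cdot p+c_1$, and likewise $\vartheta_2=a_2\cdot q+c_2$.

Finally, $a_1-a_2$ is orthogonal to the Lorentz orbit of $p-p'\neq0$, so $a_1=a_2$. ∎

Call $i$ and $j$ *partners* if $T(\mathcal K_i\otimes\mathcal K_j)\neq0$. By the definition of $\mathcal K$, every index has a partner, possibly itself.

**Proposition 4.2.2.** *There are continuous homomorphisms $a_i:\mathcal N_0\to\mathbb R^4$ and $\rho_i:\mathcal N_0\to U(d_i)$ such that*
$$\sigma_p^i\simeq e^{ia_i(\cdot)\cdot p}\,\rho_i\qquad\text{for all }p\in H_{m_i}.$$
*If $i$ and $j$ are partners, then $a_i=a_j$.*

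*Proof.* Let $i,j$ be partners. Let $\mathsf C$ be the set of collisions for which $\sigma^i_p\otimes\sigma_q^j$ and $\sigma^i_{p'}\otimes\sigma^j_{q'}$ have a common irreducible constituent. It is Lorentz invariant by Lemma 4.1.2. The compression of $K$ to $\mathcal K_i\otimes\mathcal K_j$ is nonzero, so by (4.1.1) $\mathsf C$ contains a set of positive measure.

For a collision in $\mathsf C$, let $Q$ be the closure of the joint image of $\mathcal N_0$ in the four representations $\sigma_p^i,\sigma^j_q,\sigma^i_{p'},\sigma^j_{q'}$. This is a compact connected Lie group, so it is the product of its center and its commutator subgroup.

*Step 1: determinants.* A central element of $Q$ acts in the four irreducible representations by scalars $z_1,\dots,z_4$, and $z_1z_2=z_3z_4$ because of the common constituent. Commutators have determinant one. Therefore, on $\mathsf C$,
$$(\det\sigma^i_p)^{d_j}(\det\sigma^j_q)^{d_i}=(\det\sigma^i_{p'})^{d_j}(\det\sigma^j_{q'})^{d_i}.$$
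Given $u\in\mathcal N_0$, join it to $1$ by an arc and continue the logarithms along the arc. This gives continuous functions $\vartheta_i,\vartheta_j$ with $\det\sigma_p^i(u)=e^{id_i\vartheta_i(p)}$, and similarly for $j$, which satisfy (4.2.1) on $\mathsf C$. By Lemma 4.2.1,
$$\det\sigma^i_p(u)=c_i(u)\,e^{id_i\,a_i(u)\cdot p},\qquad a_i(u)=a_j(u).$$
This formula shows that $a_i$ is a continuous homomorphism. The irreducible representations $\tilde\sigma_p=e^{-ia_i(\cdot)\cdot p}\sigma_p^i$ have a determinant which does not depend on $p$.

*Step 2: simple factors.* For an irreducible representation $\sigma$, consider the simple ideals of the Lie algebra of the compact group $\overline{\sigma(\mathcal N_0)}$. The complexified adjoint representations of $\mathcal N_0$ on these ideals will be called the *simple factors* of $\sigma$. They form a finite set of classes. This set is unchanged if $\sigma$ is multiplied by a character, and it transforms covariantly under $L$. Hence every simple factor of $\sigma_p^i$ is fixed by the stabilizer of $p$.

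Choose a collision in $\mathsf C$ at which $p$ is parallel to none of $q,p',q'$. A simple factor of $\sigma^i_p$ comes from a simple ideal $\mathfrak s$ of the Lie algebra of $Q$ which acts nontrivially in $\sigma^i_p$. By irreducibility, $\sigma^i_p$ has no nonzero $\mathfrak s$-fixed vector.

Suppose $\mathfrak s$ acted trivially in the other three representations. Then it would have no fixed vector in $\sigma_p^i\otimes\sigma_q^j$ and would act trivially in $\sigma^i_{p'}\otimes\sigma^j_{q'}$. This contradicts the definition of $\mathsf C$.

So the given simple factor is also a simple factor at a momentum which is not parallel to $p$. It is then fixed by two different conjugates of $SU(2)$. These generate $L$, because $\mathfrak{su}(2)$ is a maximal subalgebra. Thus the simple factors of $\sigma_p^i$, and hence those of $\tilde\sigma_p$, do not depend on $p$.

*Step 3: finiteness.* Let $Q_0$ be the closure of the joint image of $\mathcal N_0$ under $\det\tilde\sigma_p$ and the simple factors. Adjoin one or two of the representations $\tilde\sigma_p$ to this list. The closure of the joint image is then a connected finite covering of $Q_0$, because an element of the kernel acts in each $\tilde\sigma_p$ as a scalar of determinant one.

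Hence $\tilde\sigma_p$ defines a $d_i$-dimensional representation of the Lie algebra of $Q_0$, and the class of this representation determines the class of $\tilde\sigma_p$. The center of the Lie algebra acts by scalars which are fixed by the determinant. The semisimple part has only finitely many classes of representations of dimension $d_i$.

So only finitely many classes occur among the $\tilde\sigma_p$. Their characters are continuous in $p$, and the shell is connected. Therefore they are all equivalent to one representation $\rho_i$. ∎

### 4.3. Poincaré Invariance of the S-Matrix

After another measurable change of basis in the fibers, we have
$$u=\bigoplus_ie^{ia_i(u)\cdot P}\rho_i(u),\qquad u\in\mathcal N_0.\tag{4.3.1}$$

**Theorem 4.3.1.** *Under the Standing Assumptions, the translations on $\mathcal H_1$ extend to a continuous unitary representation $U_1$ of $ISL(2,\mathbb C)$ which leaves $\mathcal K$ invariant, and whose second quantization commutes with $S_{\mathcal K}$ and with the compression of $S$ to the two-particle space.*

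*Proof.* The Lie group $\prod_i(\mathbb R^4\times U(d_i))$ acts faithfully and continuously on $\mathcal K$ as in (4.3.1). So $u\mapsto(a_i(u),\rho_i(u))_i$ is a homeomorphism of $\mathcal N_0$ onto a connected subgroup of this Lie group. The closure of that subgroup is a connected Lie group, and it acts by elements of the closed group $\mathcal N$. Being arcwise connected, it acts by elements of $\mathcal N_0$. Hence the subgroup is closed, and $\mathcal N_0$ is a Lie group.

The group $\mathcal G_0$ is locally homeomorphic to $\mathcal N_0\times L$. A locally Euclidean topological group is a Lie group [19]. By Levi's theorem, the surjection of the Lie algebra of $\mathcal G_0$ onto the semisimple Lie algebra of $L$ splits. Since $L$ is simply connected, (4.1) splits as well. This defines $U_1$ on $\mathcal K$. On the inert vectors, which also have the form (2.2), we take a sum of representations of spin zero.

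For two-particle vectors $\Phi,\Psi$ one has
$$\langle\Phi,(S-1)\Psi\rangle=\langle M_{\rm out}\Phi,(M_{\rm in}-M_{\rm out})\Psi\rangle=\langle(M_{\rm out}-M_{\rm in})\Phi,M_{\rm in}\Psi\rangle.$$
This vanishes if $\Phi$ or $\Psi$ has an inert factor, which gives the last assertion. ∎

Together with Corollary 3.2.2, this proves part 1 of the Main Theorem.

**Corollary 4.3.2.** *If the Interaction Condition holds, then $\Gamma(U_1)$ commutes with $S$, and $\mathcal G_0\cong ISL(2,\mathbb C)\times\mathcal C$. Here $\mathcal C$ is a compact connected Lie group of unitaries commuting with $U_1$.*

*Proof.* We have $\mathcal K=\mathcal H_1$. The graph of the partner relation is connected, so all the $a_i$ coincide. Thus $\mathcal N_0=U(\mathbb R^4)\times\mathcal C$, where $\mathcal C$ is the kernel of $a_i$. The group $\mathcal C$ is the largest compact subgroup of $\mathcal N_0$, so it is normalized by $U_1(L)$. The identity component of the automorphism group of a compact connected Lie group is compact. Hence $L$ acts trivially on $\mathcal C$. ∎

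## V. From the S-Matrix Back to the Net

Throughout this chapter we assume the Interaction Condition. Let $W\in\mathcal W_0$. By Corollary 4.3.2, the generator of $\Delta_W^{it}$ on $\mathcal H_1$ has the form
$$B_W+Y_W,\qquad Y_W=x_W\cdot P+X_W.$$
Here $B_W$ generates $U_1(\Lambda_W(t))$, $x_W\in\mathbb R^4$, and $iX_W$ is a bounded operator in the Lie algebra of $\mathcal C$.

Write $x_W=b_W-\dot\Lambda_W(0)y_W$, with $b_W$ parallel and $y_W$ orthogonal to the edge of $W$. Then, on $\mathcal H_1$,
$$\Delta_W^{it}=U(y_W)\,e^{itZ_W}\,U_1(\Lambda_W(t))\,U(-y_W),\qquad Z_W=b_W\cdot P+X_W.\tag{5.1}$$
We shall show that $Z_W=0$, and that the $y_W$ vanish for a suitable choice of $U_1$.

### 5.1. Analytic Continuation to the Complex Lorentz Group

For covariant nets, one-particle wave functions were continued to the complex mass shell in [9], and this is the basis of [20]. Here we do not yet know that $U_1$ respects localization, so we obtain the continuation from the modular groups.

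A *local vector* is a vector $\xi=E(\mathsf H)A\Omega$ with $A=A^*$ local. The local vectors are total in $\mathcal H_1$.

**Lemma 5.1.1.** *Let $\xi$ be a local vector and let $D\subset\mathsf H$ be compact. Then $t\mapsto E(D)\Delta_W^{it}\xi$ extends to an entire function $F_W(z)$ of period $i$, with $F_W(-i/2)=E(D)J_W\xi$. It is locally bounded in $(z,W)\in\mathbb C\times\mathcal W_0$.*

*Proof.* Choose $a\in W$, orthogonal to the edge, with $A\in\mathcal R(W-a)\cap\mathcal R(W+a)'$. This can be done with $a$ locally bounded in $W$. Put $\xi_\pm=U(\pm a)\xi$.

By modular theory, $\Delta_W^{iz}\xi_\pm$ is continuous and bounded by $\|\xi\|$ on the strip $0\le\mp\operatorname{Im}z\le1/2$, and analytic inside it. Moreover $\Delta_W^{\pm1/2}\xi_\pm=J_W\xi_\pm$. By (2.1), the functions
$$E(D)\,e^{\mp iP\cdot\Lambda_W(z)a}\,\Delta_W^{iz}\xi_\pm$$
continue $E(D)\Delta_W^{it}\xi$ into the two strips. Since $\Lambda_W(t\mp i/2)a=-\Lambda_W(t)a$, both take the value $E(D)\Delta_W^{it}J_W\xi$ at $z=t\mp i/2$. Morera's theorem gives the periodic entire extension, and the bound can be read off from the formula. ∎

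**Lemma 5.1.2.** *The quantities $y_W$, $b_W$ and $X_W$ are locally bounded in $W\in\mathcal W_0$.*

*Proof.* Let $\xi$ be a local vector, and let $\eta$ be a smooth vector for $U_1$ with compact momentum support. By Lemma 5.1.1 and Cauchy's estimate, $\langle(B_W+Y_W)\eta,\xi\rangle$ is locally bounded in $W$. So is $\langle B_W\eta,\xi\rangle$. The functionals $Y\mapsto\langle Y\eta,\xi\rangle$ separate the points of the finite-dimensional Lie algebra of $\mathcal N_0$. Hence $Y_W$ is locally bounded. ∎

**Proposition 5.1.3.** *One has $Z_W=0$. The representation $U_1$ descends to $\mathcal P_+^\uparrow$ and extends to an (anti)unitary representation of $\mathcal P_+$ such that, on $\mathcal H_1$,*
$$J_W=U(y_W)\,U_1(j_W)\,U(-y_W),\qquad W\in\mathcal W_0.$$

*Proof.* Let $\xi$ be a local vector, and let $\eta$ have compact momentum support $D$. Put $f_\eta(\Lambda)=\langle\eta,U_1(\Lambda)\xi\rangle$. By (5.1), the function $f_\eta(\Lambda_W(t))$ has the entire extension
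$$\big\langle\eta,\;e^{-izZ_W}\,e^{iP\cdot(\Lambda_W(z)-1)y_W}\,F_W(z)\big\rangle.\tag{5.1.1}$$
The operators occurring here are bounded on $E(D)\mathcal H_1$. Furthermore,
$$f_\eta(\Lambda_1\Lambda_W(t)\Lambda_2)=f_{U_1(\Lambda_1\Lambda_2)^{-1}\eta}\big(\Lambda_{\Lambda_2^{-1}W}(t)\big).$$
By the two preceding lemmas, $f_\eta$ satisfies the hypothesis of Lemma A.1. It therefore extends holomorphically to $L_{\mathbb C}=SL(2,\mathbb C)\times SL(2,\mathbb C)$, in which $L$ is embedded by $\Lambda\mapsto(\Lambda,\bar\Lambda)$.

In $L_{\mathbb C}$ one has
$$\Lambda_W(-i)=(-1,-1),\qquad\Lambda_W(-i/2)=r_W\zeta,\qquad\zeta=(1,-1),$$
where $r_W\in L$ covers the rotation by $\pi$ in the edge of $W$. These relations are immediate for $\Lambda_W(t)=\operatorname{diag}(e^{-\pi t},e^{\pi t})$, and they follow in general by conjugation.

Putting $z=-i$ in (5.1.1) gives $\langle e^{-Z_W}\eta,\xi\rangle=\langle\eta,U_1(-1)\xi\rangle$, where $-1\in L$. So the positive operator $e^{-Z_W}$ agrees with the unitary $U_1(-1)$ on each $E(D)\mathcal H_1$. Hence $Z_W=0$ and $U_1(-1)=1$.

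Now put $z=-i/2$, and use the identity $f_{U_1(r_W)\eta}(r_W\zeta)=f_\eta(\zeta)$. With $\widehat J_W=U(-y_W)J_WU(y_W)=U(-2y_W)J_W$ we obtain
$$\langle\eta,U_1(r_W)^{-1}\widehat J_W\xi\rangle=f_\eta(\zeta).$$
Thus the antiunitary operator $\Theta=U_1(r_W)^{-1}\widehat J_W$ does not depend on $W$.

Since $J_W$ commutes with $\Delta_W^{it}$, the operator $\Theta$ commutes with $U_1(\Lambda_W(t))$. This holds for every $W$, so $\Theta$ commutes with $U_1(L)$. Moreover $\Theta U(x)\Theta^{-1}=U(-x)$ by (2.1), and $\Theta^2=\widehat J_W^{\,2}=1$. Representing the total reflection $x\mapsto-x$ by $\Theta$ gives the required extension. ∎

### 5.2. The Modular Objects on the One-Particle Space

The displacements $y_W$ are invisible in the S-matrix. They are excluded by the existence of observables in arbitrarily small regions. We use Kuckert's empty-intersection theorem [16], and only for the net of the free scalar field. It states that if a local operator commutes with the algebras of wedges $W_1',\dots,W_n'$ and is not a multiple of the identity, then $\overline{W_1}\cap\dots\cap\overline{W_n}\neq\emptyset$.

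For any wedge $W$, let $\mathsf V_1(W)$ be the real subspace of vectors $\xi\in\mathcal H_1$ with $U_1(\Lambda_W(-i/2))\xi=U_1(j_W)\xi$. These spaces are isotonous and covariant under $U_1$, and $\mathsf V_1(W')$ is the symplectic complement of $\mathsf V_1(W)$ [7].

The representation $U_1$ has positive masses, integer spins and finite multiplicity. It is therefore the one-particle representation of a finite family of free Hermitian fields. By [2] and the Reeh–Schlieder theorem for those fields, $\mathsf V_1(\mathcal O)=\bigcap_{W\supset\mathcal O}\mathsf V_1(W)$ is total in $\mathcal H_1$ for every double cone $\mathcal O$.

Put $\mathsf V(W)=\overline{\mathcal R(W)_{sa}\Omega}$. By (5.1) and Proposition 5.1.3,
$$E(\mathsf H)\,\mathsf V(W+x)=\mathsf V_1(W+x+y_W),\qquad W\in\mathcal W_0,\ x\in\mathbb R^4.\tag{5.2.1}$$

**Theorem 5.2.1.** *Under the Standing Assumptions and the Interaction Condition, there is a unique (anti)unitary representation $U_1$ of $\mathcal P_+$ on $\mathcal H_1$ such that, for every wedge $W$,*
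$$\Delta_W^{it}=U_1(\Lambda_W(t)),\qquad J_W=U_1(j_W)\qquad\text{on }\mathcal H_1.$$
*It extends the translations, and $\Gamma(U_1(\mathcal P_+^\uparrow))$ commutes with $S$. The operator $\Theta$ representing the total reflection satisfies $\Gamma(\Theta)S\,\Gamma(\Theta)=S^*$.*

*Proof.* Fix a double cone $\mathcal O=-\mathcal O$. For each $W\in\mathcal W_0$ choose $a_W\in W$ with $\mathcal O\subset W-a_W$. Then also $\mathcal O\subset W'+a_W$.

Let $\varepsilon>0$, and let $m$ be one of the particle masses. By (ii) there is a nonzero vector $\xi\in E(H_m)\mathcal A(\varepsilon\mathcal O)_{sa}\Omega$. Choose $\eta\in\mathsf V_1(\varepsilon\mathcal O)$, smooth under translations, with $\langle\eta,\xi\rangle\neq0$. Then
$$\varphi(x)=\operatorname{Im}\langle U(x)\eta,\xi\rangle$$
is a smooth real solution of the Klein–Gordon equation. It is not zero, because its positive and negative frequency parts cannot cancel.

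By (5.2.1), $\xi\in\mathsf V_1(W+y_W-\varepsilon a_W)$. Hence $\varphi$ vanishes on $W'+y_W-2\varepsilon a_W$ for every $W\in\mathcal W_0$. The six wedges along the coordinate axes show that $\varphi$ has compactly supported Cauchy data.

The Weyl operator of the free scalar field with these Cauchy data is local and is not a multiple of the identity. It commutes with the algebra of any open region on which $\varphi$ vanishes. By Kuckert's theorem, any finitely many of the closed wedges $\overline W+y_W-2\varepsilon a_W$ have a common point.

These closed wedges decrease with $\varepsilon$, and the six along the coordinate axes have compact intersection. Hence there is a point $x_*$ which lies in $\overline W+y_W$ for all $W\in\mathcal W_0$. Conjugating $U_1$ with $U(x_*)$, we may assume $x_*=0$, that is, $-y_W\in\overline W$ for all $W\in\mathcal W_0$.

Isotony, locality and (5.2.1) now give
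$$\mathsf V_1(W')\subset\mathsf V_1(W'+y_{W'})\subset\mathsf V_1(W'+y_W)\subset\mathsf V_1(W').$$
So $U(y_W)$ maps $\mathsf V_1(W')$ onto itself. It therefore commutes with the modular group of this subspace, which consists of the operators $U_1(\Lambda_W(t))$. This forces $y_W=0$.

The formulas for general wedges follow by translation. Uniqueness holds because the boosts and reflections generate $\mathcal P_+$. The statements about $S$ follow from Theorem 3.1.1. ∎

This is part 2 of the Main Theorem.

### 5.3. Covariance, Duality and Geometric Modular Action

The real subspace $\mathsf V(W)$ does not by itself determine $\mathcal R(W)$. Locality bridges this gap, by a variant of an argument in [16].

**Lemma 5.3.1.** *Let $A=A^*\in\mathcal R(W_1)$ and $A\Omega\in\mathsf V(W_2)$. If $W_1'\cap W_2'\ne\emptyset$, then $A\in\mathcal R(W_2)$.*

*Proof.* Since $A\Omega\in\mathsf V(W_2)$, one has $\langle\Omega,[A,B]\Omega\rangle=0$ for all $B\in\mathcal R(W_2)'$. Let $C_1,C_2$ be localized in a double cone in $W_1'\cap W_2'$. They commute with $A$ and belong to $\mathcal R(W_2)'$. Hence
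$$\langle C_1\Omega,[A,B]C_2\Omega\rangle=\langle\Omega,[A,C_1^*BC_2]\Omega\rangle=0.$$
By (ii), $[A,B]=0$. ∎

**Theorem 5.3.2.** *Assume the Standing Assumptions, the Interaction Condition and asymptotic completeness, $M_{\rm out}\Gamma(\mathcal H_1)=\mathcal H$. Then the translations extend to a continuous (anti)unitary representation $U$ of $\mathcal P_+$ on $\mathcal H$ with the following properties.*

1. *$\Delta_W^{it}=U(\Lambda_W(t))$, $J_W=U(j_W)$ and $\mathcal R(W)'=\mathcal R(W')$ for all wedges $W$.*
2. *$U(\lambda)\mathcal R(W)U(\lambda)^{-1}=\mathcal R(\lambda W)$ for all $\lambda\in\mathcal P_+$.*
3. *The algebras $\mathcal A^d(\mathcal O)=\bigcap_{W\supset\mathcal O}\mathcal R(W)$ form a local net which contains $\mathcal A$ and is covariant under $U$. If $\mathcal A$ satisfies Haag duality, then $\mathcal A=\mathcal A^d$.*

*Proof.* By Theorem 3.1.1 and completeness, an element of the group generated by the translations, the $\Delta_W^{it}$ and the $J_W$ is determined by its restriction to $\mathcal H_1$. Let $U(\lambda)$ be the element which restricts to $U_1(\lambda)$. This defines a representation of $\mathcal P_+$. It is continuous, since $U(\lambda)=M_{\rm out}\Gamma(U_1(\lambda))M_{\rm out}^*$ on $\mathcal P_+^\uparrow$.

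The formulas for $\Delta_W^{it}$ and $J_W$ hold by construction. They imply $U(\lambda)\mathsf V(W)=\mathsf V(\lambda W)$ for $\lambda\in\mathcal P_+^\uparrow$. They also show that $\mathcal R(W')\subset\mathcal R(W)'$ is stable under the modular group of $\mathcal R(W)'$. Since $\Omega$ is cyclic for the smaller algebra, the two are equal. This proves 1.

Let $\lambda=\Lambda_{W_0}(t)$ with $W_0\in\mathcal W_0$. Let $A=A^*\in\mathcal A(\mathcal O)$, and put $A_\lambda=U(\lambda)AU(\lambda)^{-1}$. Then $A_\lambda\Omega\in\mathsf V(W)$ for every wedge $W\supset\lambda\mathcal O$. Choose $x$ with $\mathcal O\subset W_0+x$. By (2.1), $A_\lambda$ belongs to the algebra of the wedge $W_0+\lambda x\supset\lambda\mathcal O$.

The set of wedges containing $\lambda\mathcal O$ is connected, being a bundle of quadrants over the space of pairs of distinct null directions. Nearby wedges have intersecting causal complements. Repeated use of Lemma 5.3.1 therefore gives $A_\lambda\in\mathcal R(W)$ for every $W\supset\lambda\mathcal O$.

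It follows that $U(\lambda)\mathcal R(W)U(\lambda)^{-1}\subset\mathcal R(\lambda W)$ for all wedges $W$. Replacing $t$ by $-t$ gives equality. Boosts and translations generate $\mathcal P_+^\uparrow$. For given $W$, every other element of $\mathcal P_+$ is the product of an element of $\mathcal P_+^\uparrow$ with $j_W$, and $J_W\mathcal R(W)J_W=\mathcal R(W')$. This proves 2.

Assertion 3 follows because any two spacelike separated double cones lie in complementary wedges. ∎

This completes the proof of the Main Theorem. In particular,
$$J_{W_1}\mathcal R(W_2)J_{W_1}=\mathcal R(j_{W_1}W_2),$$
which is the relation (1.1) postulated in [8]. The Modular Stability Condition of [8] holds as well: the reflections $j_W$ generate $\mathcal P_+$, so the modular unitaries lie in the group generated by the modular conjugations.

## VI. Summary and Further Remarks

The argument had three steps. Locality and the spectrum condition make each wedge modular group a symmetry of the S-matrix. Scattering forces these symmetries into a finite-dimensional Lie group, which then contains a representation of the Lorentz group. Locality identifies this representation with the modular data and transfers it to the algebras.

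Some interaction is necessary for the statements about the net. The time derivative of a free scalar field generates a net which satisfies the Standing Assumptions and is asymptotically complete, but which violates wedge duality [21][13]. The amount of interaction required is small. For a single particle without internal degrees of freedom, it suffices that one incoming two-particle state differs from the corresponding outgoing state. No analyticity of the amplitude was assumed.

The result has the following limits.

- Only Bose commutation relations and massive particles have been treated.
- If inert particles are present, Theorem 4.3.1 does not cover amplitudes with more than two incoming or outgoing particles in which they occur. For those amplitudes we have only Theorem 3.1.1, which gives Lorentz invariance up to momentum dependent unitaries on the internal states.
- No interacting four-dimensional net satisfying our assumptions is known to us. Like the Coleman–Mandula theorem, our theorem is a constraint on any such theory.

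Within these limits, a translation invariant theory which predicts Lorentz violating cross sections must give up either Einstein causality or the positivity of the energy in some inertial frame.

## Appendix. Entire Functions on the Lorentz Group

**Lemma A.1.** *Let $f$ be a continuous function on $L$. Suppose that for each $W\in\mathcal W_0$ and all $\Lambda_1,\Lambda_2\in L$ the function $t\mapsto f(\Lambda_1\Lambda_W(t)\Lambda_2)$ has an entire extension, and that this extension is locally bounded in $(z,\Lambda_1,\Lambda_2)$. Then $f$ extends holomorphically to $L_{\mathbb C}$.*

*Proof.* Choose six wedges whose boost generators form a basis of the Lie algebra, and put $\Phi(z)=\Lambda_{W_1}(z_1)\cdots\Lambda_{W_6}(z_6)$ for $z\in\mathbb C^6$. The function
$$F_k(z^1,\dots,z^k)=f\big(\Phi(z^1)\cdots\Phi(z^k)\big)$$
is defined on $\mathbb R^{6k}$. It is entire in each variable separately, with locally uniform bounds.

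We apply Bernstein's argument. On any cube, the Chebyshev coefficients of $F_k$ satisfy $|c_n|\le C_\rho\,\rho^{-n_j}$ for every $\rho>1$ and every $j$. Hence $|c_n|\le C_\rho\,\rho^{-|n|/6k}$, and $F_k$ extends to an entire function on $\mathbb C^{6k}$.

Choose balls $B'\subset B$ about $0\in\mathbb C^6$ such that $\Phi$ is biholomorphic on $B$, and such that $\Phi(z)\Phi(w)=\Phi(\mu(z,w))$ with a holomorphic map $\mu:B'\times B'\to B$ which is real at real points. By the identity theorem,
$$F_{k+1}(z^1,\dots,z^k,w)=F_k(z^1,\dots,z^{k-1},\mu(z^k,w)),\qquad z^k,w\in B'.$$

Any path in $L_{\mathbb C}$ starting at $1$ can be subdivided at points $g_k=\Phi(z^1)\cdots\Phi(z^k)$, with all $z^j\in B'$, so that the piece starting at $g_k$ lies in $g_k\Phi(B')$. By the last formula, the function elements
$$g_k\Phi(w)\mapsto F_{k+1}(z^1,\dots,z^k,w),\qquad w\in B,$$
continue the germ of $f$ at $1$ along this path. Since $L_{\mathbb C}$ is simply connected, the monodromy theorem gives a holomorphic function on $L_{\mathbb C}$. Continuation along real paths shows that it extends $f$. ∎
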